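\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Li}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\itr}{int}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Definition}[Proposition]{Definition}

\title{The Severi problem for toric surfaces in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Li$ be an ample line bundle on a projective toric surface $X$ over an algebraically closed field, and let $V_g\subset|\Li|$ be the Severi variety of integral curves of genus $g$. We prove that $V_g$ is irreducible whenever $X$ is smooth, with no restriction on $\Li$, on $g$ or on the characteristic. For arbitrary $X$, we show that the components of $V_g$ correspond to the sublattices singled out by Lang and Tyomkin, as soon as $\Li$ has degree at least $6$ on every invariant curve. This holds even when the characteristic divides the indices of these sublattices. We end with components of $V_1$, in positive characteristic, whose closure does not contain $V_0$.
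\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\geqslant0$, and let $(X,\Li)$ be the polarised toric surface over $k$ given by a lattice polygon $\Delta\subset M_\R$ with a vertex at the origin. The Severi variety $V_g\subset|\Li|$ consists of the integral curves of geometric genus $g$ that avoid the singular points of $X$. Here $0\leqslant g\leqslant p_a:=|\itr(\Delta)\cap M|$. The Severi problem asks for the irreducible components of $V_g$.

Harris \cite{Ha} proved irreducibility for the complex plane in two steps: every component contains the rational curves in its closure, and the monodromy on the nodes of a rational curve is the full symmetric group. Tyomkin \cite{Ty07} treated Hirzebruch surfaces, and later found reducible examples on singular toric surfaces \cite{Ty13,Ty14}. Lang \cite{La} computed the monodromy on any complex toric surface for $\Li$ large in terms of $X$, and conjectured that it is the full symmetric group whenever $X$ is smooth. Lang and Tyomkin \cite{LT} then bounded the number of components from below by a count of sublattices of $M$. They expected this bound to be sharp for sufficiently ample $\Li$.

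In positive characteristic, even the case of the plane is recent \cite{CHT23}. The most general results are those of Christ, He and Tyomkin \cite{CHT22,CHT25}. In \cite{CHT25} they prove irreducibility in all characteristics for a class of $h$-transverse polygons, which includes Hirzebruch and toric del Pezzo surfaces, and deduce the irreducibility of Hurwitz spaces. Their method uses floor decompositions of tropical curves, which exist only for $h$-transverse polygons. The next two theorems place no such restriction on the fan.

\begin{Theorem}\label{thm:smooth}
Let $X$ be smooth. In any characteristic, for any ample $\Li$ and any $0\leqslant g\leqslant p_a$, the variety $V_g$ is non-empty and irreducible, and its general member is nodal.
\end{Theorem}

Denote by $M_\Delta\subset M$ the lattice generated by $\partial\Delta\cap M$.

\begin{Theorem}\label{thm:long}
Let $X$ be any projective toric surface, and assume that $\Li$ has degree at least $6$ on each invariant curve. In any characteristic and for any $g\geqslant1$, the irreducible components of $V_g$ are in bijection with the lattices $M'$ such that
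\[M_\Delta\subset M'\subset M\qquad\text{and}\qquad|\itr(\Delta)\cap M'|\geqslant g.\]
\end{Theorem}

Theorem \ref{thm:long} confirms the expectation of \cite{LT}, with a constant that depends neither on $X$ nor on $p$. Some hypothesis on $\Li$ is needed, because of the kites of \cite{La,LT}. We do not claim that $6$ is optimal, and we do not classify the components for singular $X$ and smaller $\Li$.

Both theorems follow from a degeneration statement, Theorem \ref{thm:degen}, and a monodromy statement, Theorem \ref{thm:mono}. The latter also gives Lang's conjecture in all characteristics when $-K_X\cdot\Li\geqslant9$. The two steps of Harris cannot be followed literally. When $p$ divides $[M:M_\Delta]$, the general rational curve need not be nodal \cite{Ty13}, and we show in Section \ref{sec:unexpected} that it need not lie in the closure of a given component. We therefore stop the degeneration in genus one.

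The proof goes as follows. In Section \ref{sec:obs} we attach a lattice to each component. Section \ref{sec:types} sets up the tropical wall-crossing, whose principle comes from \cite{CHT23,CHT24}.

In Section \ref{sec:tri} we show that, for any $\Delta$, every component has a tropical limit dual to a triangulation of $\Delta$ with $g$ interior vertices. For this we glue the triangles dual to a tropical curve into a flat surface and maximise its area.

In Section \ref{sec:patch} we shrink the cycle around one interior vertex to a curve of genus one. Passing to another cusp of a modular curve either lowers the genus or moves the vertex.

In Section \ref{sec:comb} we use these moves to force the genus to drop. In Section \ref{sec:mono} we compute the monodromy with the help of Weil's bound for character sums, and we finish the proofs.

\section{Setting}\label{sec:setting}

Let $N$ be the dual of $M=\Z^2$, and let $T=N\otimes\G_m$, with characters $z^m$. Put $\partial:=\partial\Delta\cap M$ and $b:=|\partial|=-K_X\cdot\Li$. The quarter turn $\rho:M\to N$ is defined by $\langle m,\rho(v)\rangle=\det(v,m)$. It takes the $b$ primitive segments of $\partial\Delta$, oriented counter-clockwise, to their inner normals $\nu_1,\dots,\nu_b$. A vertex of $\Delta$ is \emph{smooth} if its two primitive segments generate $M$. The polygon is \emph{smooth} if all its vertices are, and \emph{long} if all its sides have lattice length at least $6$.

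By \cite[Proposition 2.7]{CHT23}, each component of $V_g$ has dimension $b+g-1$, and its general member is transverse to the toric boundary. The normalisation $C$ of such a curve carries marked points $x_1,\dots,x_b$ such that
\[D_m:=\textstyle\sum_i\langle m,\nu_i\rangle x_i\]
is principal for all $m\in M$. Conversely, a marked curve with this property has a map $\phi:C\to X$ with $\operatorname{div}\phi^*z^m=D_m$, unique up to translation by $T$. If the image of some $x_i$ has no other preimage, then $\phi$ is birational onto its image, since $\nu_i$ is primitive.

\begin{Definition}
A \emph{family} of genus $g$ is a closed irreducible subset $W\subset\mathcal M_{g,b}$ of dimension $d:=g+b-3$, on which all the $D_m$, $m\in M$, are principal, and at whose generic point $\phi$ is birational onto its image.
\end{Definition}

The curves $\phi(C)$ coming from a family $W$ are dense in a component $V(W)$ of $V_g$, and every component arises in this way. We recall the classical local picture at a nodal curve.

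\begin{Lemma}\label{lem:branches}
Let $U$ be a component of $V_\gamma$ whose general member is nodal, and let $\gamma\leqslant g\leqslant p_a$. Then $U$ lies in the closure of a component of $V_g$, and the general member of any such component is nodal. The component is unique if the monodromy of $U$ on the nodes is the full symmetric group.
\end{Lemma}

\begin{proof}
The nodes of a general curve of $U$ impose independent conditions on $|\Li|$, because $H^1(X,\mathcal O)=0$ and $H^1(C,\omega_C(\sum x_i))=0$. Near this curve, the closure of $V_g$ is therefore a union of smooth branches, one for each set of $g-\gamma$ nodes to be smoothed. The monodromy permutes the branches as it permutes these sets.
\end{proof}

\section{Obstructions}\label{sec:obs}

In this section we give an algebraic form of the lattice invariant of \cite{LT}, which grew out of the obstruction map of \cite{La}.

Let $W$ be a family. Let $M^W\supset M$ be the lattice of those $m\in M_\Q$ for which $D_m$ is integral and principal on the generic curve of $W$. Its dual has the form $\rho(M_W)$ with $M_\Delta\subset M_W\subset M$. We call $M_W$ the \emph{lattice} of $W$ and of $V(W)$, and we call $W$ \emph{primitive} if $M_W=M$. The map $\phi$ lifts to the torus $\rho(M_W)\otimes\G_m$. In this way, a family with lattice $M'$ is a primitive family for the polygon $\Delta$ regarded in the lattice $M'$.

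Put $n:=[M:M_\Delta]$. Since $\nu_1$ is primitive, there is a basis of $N$ in which $\nu_i=(n\alpha_i,\beta_i)$, where the vectors $(\alpha_i,\beta_i)$ generate $\Z^2$. Let $W_0:=\mathcal M_{0,b}$, and let $W_1\subset\mathcal M_{1,b}$ be the locus where
\[\textstyle\sum\beta_ix_i=0\quad\text{and}\quad\eta:=\sum\alpha_ix_i\ \text{ has exact order }n\text{ in }\Pic^0C.\]

\begin{Lemma}\label{lem:low}
The locus $W_1$ is empty or irreducible of dimension $b-2$. Hence there is at most one primitive family of genus one.
\end{Lemma}

\begin{proof}
The moduli curve of pairs $(C,\eta)$ with $\eta$ of exact order $n$ is irreducible. When $p$ divides $n$, this is Igusa's theorem \cite[\S12.6]{KM}. For fixed $(C,\eta)$, the two equations define a coset of an abelian subvariety of $C^b$ of codimension two.
\end{proof}

The same reduction to modular curves is used for complex kites in \cite[Proposition 3.1]{LT}.

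\section{Tropical types}\label{sec:types}

From here to the end of Section \ref{sec:comb}, we fix a family $W$ of genus $g\geqslant1$. Let $C$ be its generic curve, over an algebraic closure $K$ of $k(W)$.

A \emph{type} $\Theta$ is a stable weighted graph of genus $g$ with $b$ legs, together with slopes $u_e\in N$ on the oriented edges. The legs have slopes $\nu_i$, and the outgoing slopes add up to zero at each vertex. The cone of $\Theta$ is
\[\sigma_\Theta:=\Big\{\ell\in\R_{>0}^{E}\ \Big|\ \sum_{e\in c}\ell_eu_e=0\text{ for every oriented cycle }c\Big\},\]
where $E$ is the set of edges. Its points are the tropical curves of type $\Theta$ in $N_\R$, up to translation. Only finitely many types have a non-empty cone. The lengths and the legs determine the slopes: the difference $u'$ of two systems of slopes satisfies $\sum\ell_e|u'_e|^2=0$. A face of $\overline\sigma_\Theta$ gives a new type, in which the edges of length zero are contracted. We call it a \emph{face} of $\Theta$.

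A \emph{reduction} is the stable reduction of $C$ at a valuation of $K$, of any rank, that is trivial on $k$. Its \emph{dimension} is the transcendence degree over $k$ of its moduli point. We use the following standard facts on tropicalisation; see for instance \cite{CHT23,CHT24}.

\begin{itemize}
\item After a translation, $\phi$ reduces on each component $C_t$ to a map $\phi_t$ to $T$, regular away from the special points. The orders of $\phi_t$ at these points are the slopes of a type.
\item Write the node $e$ as $xy=q_e$. For a cycle $c$ and $m\in M$, the product $\prod_{e\in c}q_e^{\langle m,u_e\rangle}$ is a unit. Its residue is a product, over the vertices $t$ of $c$, of ratios of leading coefficients of $\phi_t^*z^m$ at the two nodes. In particular, the lengths $\val(q_e)$ satisfy the equations of $\sigma_\Theta$.
\item A valuation of the residue field degenerates each $(C_t,\phi_t)$. The type of the composite valuation is obtained by inserting the types of these degenerations at the vertices. We say that the first reduction \emph{specialises} to the second.
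\end{itemize}

A type \emph{occurs} if it is the type of a reduction. It is \emph{tight} if, in addition, all reductions of this type have dimension at most $d-\dim\sigma_\Theta$.

\begin{Lemma}\label{lem:face}
Let $\Theta'$ be a face of a tight type $\Theta$. Every reduction of type $\Theta$ is a specialisation of a reduction of type $\Theta'$ and of dimension $d-\dim\sigma_{\Theta'}$.
\end{Lemma}

\begin{proof}
Take an affine \'etale chart of $\overline{\mathcal M}_{g,b}$ at the given reduction, on which the $q_e$ are defined and account for all the nodes. Let $Y$ be the component of the preimage of $\overline W$ on which the valuation is centred. Let $Q$ be the monoid of those $u\in\Z^E$ that are non-negative on $\sigma:=\sigma_\Theta$, and split it as $(\sigma^\perp\cap\Z^E)\oplus Q'$. We obtain a morphism
\[\pi:Y':=\Spec\mathcal O(Y)[q^u:u\in Q]\longrightarrow\Spec k[Q']\]
to the normal toric variety of $\overline\sigma$. The given valuation has a centre $y\in Y'$ over the fixed point.

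Let $y'$ be any point over the orbit of a face $\tau$. A valuation centred at $y'$ has the type attached to $\tau$, since lengths determine slopes. The field $k(y')$ is generated over the residue field on $Y$ by the $q^u$ with $u\in\tau^\perp$. Now $\tau^\perp$ is spanned over $\Q$ by the contracted edges and by the cycle equations of the contracted type. The maps $\phi_t$ are determined up to translation by the reduction and the slopes. So the residue formula above shows that $k(y')$ is algebraic over the field of moduli of the reduction.

By tightness, the fibre of $\pi$ over the fixed point has dimension at most $d-\dim\sigma$. Thus $\pi$ is dominant and equidimensional near $y$, and it is open there by Chevalley's criterion \cite[14.4.4]{EGA}. Hence $y$ is a specialisation of a generic point $y'$ of the fibre over the generic point of the orbit of $\tau$. This point has transcendence degree $d-\dim\tau$. Compose a valuation centred at $y'$ with a real valuation of its residue field centred at $y$.
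\end{proof}

We recover the wall-crossing rule of \cite{CHT23,CHT24}.

\begin{Corollary}\label{cor:wall}
Suppose that a weightless trivalent type occurs and that its cone has dimension $d$. If one of its faces contracts a single edge to a four-valent vertex, then the three resolutions of this vertex occur, and their cones have dimension $d$.
\end{Corollary}

\begin{proof}
The type is tight and the face has dimension $d-1$. So the face has a reduction in which the cross-ratio of the four-valent vertex is transcendental. Specialise it to $0$, $1$ or $\infty$. The span of the face is a hyperplane in the span of each resulting cone.
\end{proof}

\section{Triangulations}\label{sec:tri}

Let $B\subset\Delta\cap M$ consist of $\partial$ and of $g$ interior points. A regular triangulation of $\Delta$ with vertex set $B$ has a dual type of genus $g$. We call $B$ \emph{admissible} if all these types occur. The aim of this section is the following result, which needs no assumption on $\Delta$.

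\begin{Theorem}\label{thm:tri}
Every family has an admissible set.
\end{Theorem}

A type with non-empty cone is \emph{simple} if it is weightless and trivalent and the slopes at each vertex span $N_\R$. The next three lemmas are dimension counts in the spirit of \cite{Mi,GM,Ty13}.

\begin{Lemma}\label{lem:sweep}
Take a type with non-empty cone and contract its edges of slope zero. Let $\lambda$ be the number of parameters on which the lines supporting the edges and legs depend, translations included. Let $v$ be the number of vertices from which at least three directions leave. Then $2\lambda\leqslant b+v$, and the inequality is strict if some vertex has at least four directions.
\end{Lemma}

\begin{proof}
Sweep the plane downwards with a generic linear function, and count one parameter for each upward leg. At a vertex with two directions, the lines below are determined by the lines above. The same holds if two non-parallel edges arrive from above. Any other vertex costs at most one parameter. Now sweep upwards and add the two bounds. No vertex is charged twice. If a vertex has four or more directions, choose the linear function so that at least two lie on each side; this vertex is then never charged.
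\end{proof}

\begin{Lemma}\label{lem:simple}
Some simple type occurs.
\end{Lemma}

\begin{proof}
A curve of $V(W)$ passes through $d+2$ generic points of $T$. Choose a real valuation for which their coordinates have $\Q$-linearly independent values. The resulting type has $\lambda\geqslant d+2$, so $v\geqslant 2g-2+b$. This is the largest possible number of vertices of a stable graph, so the type is simple.
\end{proof}

Consider a simple type, and write $\xi(t)\in N_\R$ for the position of a vertex $t$. The \emph{moments} $\mu_e:=\det(\xi(t),u_e)$, where $t$ is an end of the edge or leg $e$, add up to zero at each vertex. These vertex relations cut out a space of dimension $g+b-1=d+2$. The moments determine the curve, and counting equations gives $\dim\sigma_\Theta\geqslant d$. Hence $\dim\sigma_\Theta=d$, and every linear relation between the moments is a combination of the vertex relations, with some coefficients $c(t)$. In such a relation, the coefficient of an edge is the difference of the values of $c$ at its ends, where $c=0$ at the far end of a leg.

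Note also that the edges and legs leaving a non-empty set of vertices are never all parallel. Otherwise, take a linear form vanishing on their direction and a vertex of the set where it is maximal. By balancing, the form vanishes on all slopes at this vertex.

\begin{Lemma}\label{lem:facet}
Let $Z$ be the set of edges contracted on a facet $\tau$ of a simple type. One of the following holds.
\begin{enumerate}
\item[(a)] $Z$ is a single edge, and its ends are the only two vertices that coincide identically on $\tau$.
\item[(b)] $Z$ is a triangle.
\item[(c)] $Z$ consists of two opposite edges of a trapezoid, whose other two edges are parallel.
\end{enumerate}
\end{Lemma}

\begin{proof}
Each vertex of the contracted type has at least three directions, and $\lambda=d+1$. By Lemma \ref{lem:sweep}, the contraction loses at most two vertices. A simple type has no loops or double edges, so $Z$ is an edge, a triangle or a pair of edges. In the last case, each vertex of the contracted type has exactly three directions.

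Consider this last case. Call two edges or legs \emph{twins} if they leave a vertex of the contracted type in the same direction. Twins give a linear form in their two moments that vanishes on the hyperplane spanned by $\tau$. Two different pairs of twins would thus give a non-trivial relation, supported on these pairs. We may assume $\max c>0$. The edges leaving the set where $c$ is maximal belong to the two pairs. Since $c$ is constant along $Z$, they leave in at most two directions. By balancing they are all parallel, which is impossible. So there is only one pair of twins. A five-valent vertex would carry at least two pairs. Hence there are two four-valent vertices, and the twins join them. This is (c).

Suppose finally that $Z$ is one edge and that $\xi(t_1)=\xi(t_2)$ on $\tau$, with $t_1\neq t_2$. Then $\psi(\xi(t_1))=\psi(\xi(t_2))$ on the whole cone, for some linear form $\psi\neq0$. Express each side by the moments at $t_i$. This gives a relation whose function $c$ is constant on each component of the graph with $t_1,t_2$ deleted. Each component has a leg, for otherwise the maximum principle would confine it to a line through $\xi(t_1)$ and $\xi(t_2)$. So $c$ vanishes outside $\{t_1,t_2\}$. Modulo the vertex relations at $t_1$ and $t_2$, the two expressions are then formally equal. Thus $t_1$ and $t_2$ share an edge, which must lie in $Z$.
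\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tri}]
Given a simple type, attach to each vertex the triangle with counter-clockwise sides $\rho^{-1}(u_e)$. Glue these triangles by translations along the edges. The result is a compact oriented flat surface $\Sigma$, with $b$ boundary sides. We call the vertices of its triangulation \emph{corners}. A corner is \emph{singular} if it is interior with angle greater than $2\pi$, or on the boundary with angle greater than $\pi$.

A function $f$ on the corners extends affinely to each triangle. Placing each vertex of the type at the corresponding $-\nabla f$ gives lengths $\ell_e(f)$ in the span of $\sigma_\Theta$. The length $\ell_e(f)$ is positive exactly when $f$ is strictly convex across the side dual to $e$.

Among the simple types that occur, consider those for which $\Sigma$ has the largest area. We claim that they have no singular corner. If not, choose such a type and a singular corner $v$ with $\int_\Sigma f_v$ minimal, where $f_v$ is $1$ at $v$ and $0$ at the other corners.

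The function $f_v$ is not locally convex. Indeed, $v$ is the midpoint of a straight segment whose other points are interior to $\Sigma$. If $f_v$ were locally convex, it would attain its maximum along this segment and so be constant. Hence there is a facet whose contracted edges have $\ell_e(f_v)<0$.

In cases (b) and (c) of Lemma \ref{lem:facet}, the triangle or trapezoid is dual to an interior corner $v'$ of angle $2\pi$. Then $\ell_e(f)$ is a positive multiple of a weighted mean of $f$ over neighbours of $v'$, minus $f(v')$. As $v\neq v'$, we get $\ell_e(f_v)\geqslant0$. So we are in case (a). The two triangles along $e$ form a plane quadrilateral, and Corollary \ref{cor:wall} applies. There are three possibilities.

If the quadrilateral is strictly convex, flip its diagonal. This keeps $\Sigma$ and $v$, and lowers $\int_\Sigma f_v$.

If it has a reflex angle, pair the two sides of this angle in the resolution. The new type is simple. One of its two new triangles is the convex hull of the quadrilateral, so the area grows.

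Suppose that it has a straight angle. This angle is at $v$, since $\ell_e(f_v)<0$. Its sides are dual to $e_1$ and $e_2$, whose slopes $u_1,u_2$ have the same direction. They are not both legs, as $v$ is singular. Take the resolution in which $e_1,e_2$ merge into an edge $e_0$ at a trivalent vertex with collinear slopes. This vertex can slide along $e_1$ and $e_2$. By (a), for a general point of the facet it reaches one of their far ends before the other, say that of $e_1$. Let $u',u''$ be the two other outgoing slopes at this end, so that $u'+u''=u_1$. Apply Corollary \ref{cor:wall} again, pairing $e_0$ with $u'$ and $e_2$ with $u''$. The new type is simple, and its area is larger because
\[|\det(u_1+u_2,u')|+|\det(u_2,u'')|>|\det(u_1,u')|.\]
Each possibility contradicts our choice, and the claim follows.

So all interior angles equal $2\pi$ and all boundary angles are at most $\pi$. By Gauss--Bonnet, $\Sigma$ is a disc or an annulus with straight boundary. The annulus is excluded, since the $\nu_i$ have at least three directions. The developing map of the disc preserves orientation and takes $\partial\Sigma$ homeomorphically to $\partial\Delta$. It therefore identifies $\Sigma$ with $\Delta$. Thus the type is dual to a regular triangulation of $\Delta$, with some vertex set $B$.

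The functions on $B$ whose lower convex hull has every point of $B$ as a vertex form an open convex cone. A generic path in this cone joins any two regular triangulations with vertex set $B$ by flips of strictly convex quadrilaterals \cite[Chapter 7]{GKZ}. By Corollary \ref{cor:wall}, the set $B$ is admissible.
\end{proof}

\section{Patchworking a curve of genus one}\label{sec:patch}

In this section we show how to move one point of an admissible set. We assume $g\geqslant2$. We say that $W$ \emph{degenerates} if there is a family $W'$ of genus $g-1$ with $M_{W'}=M_W$ and $V(W')\subset\overline{V(W)}$.

\begin{Definition}
Let $B$ be admissible, $v\in B\setminus\partial$ and $A:=B\setminus\{v\}$. Let $P\ni v$ be a convex polygon with vertices in $A$ and with no point of $A$ in its interior. The points of $A\cap P$ cut $\partial P$ into \emph{segments}, which generate a lattice $M_P$. For $v'\in M$, let $[v']\in M/M_P$ be the class of $v'-w$, where $w\in A\cap P$.

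The polygon $P$ is \emph{clean} if each of its sides not contained in $\partial\Delta$ is a single segment. The pair $(P,v)$ is \emph{movable} if $v\in\itr(P)$, or if $v\in\partial P$ and both of the following hold:
\begin{itemize}
\item at least three segments are not parallel to the one containing $v$;
\item $P$ is not a triangle, or it has a side of lattice length at least $3$ on $\partial\Delta$.
\end{itemize}
\end{Definition}

\begin{Theorem}\label{thm:move}
Assume that $W$ does not degenerate, and let $(P,v)$ be movable. There is a non-zero $\kappa\in M/M_P$ such that $A\cup\{v'\}$ is admissible for every lattice point $v'\in\itr(P)$ with $[v']=\pm\kappa$. If $P$ is clean, the same holds for $v'\in\partial P$. If $v\in\itr(P)$ and $[v]\neq0$, one can take $\kappa=[v]$.
\end{Theorem}

Let $w_1,\dots,w_r$ be the points of $A\cap P$ in counter-clockwise order, and put $u_j:=\rho(w_{j+1}-w_j)$. There is a regular subdivision $\mathcal S$ of $\Delta$ that has $P$ as a cell, has the points of $A\setminus P$ as its remaining vertices, and whose other cells are triangles. To construct it, take a non-negative convex function that vanishes on $P$ and is strictly convex near each point of $A\setminus P$. Restrict it to $A$ and perturb its values outside $P$.

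We use three kinds of types.
\begin{itemize}
\item $\Theta_1$ is dual to $\mathcal S$, with one edge or leg for each segment of $P$. The vertex dual to $P$, called the \emph{central} vertex, has weight one.
\item Let $v'$ be a lattice point inside a segment. The weightless type $\Theta_0(v')$ is defined in the same way, with this segment cut in two at $v'$.
\item $\Theta_\flat(v')$ is obtained from $\Theta_0(v')$ by letting the two parallel edges at $v'$ merge at a trivalent vertex before they reach the neighbouring triangle.
\end{itemize}
The cones of $\Theta_1$ and $\Theta_0(v')$ have dimension $|A\setminus P|=d-(r-2)$. The cone of $\Theta_\flat(v')$ has dimension $d-(r-3)$. Sliding the merging vertex either way exhibits $\Theta_1$ and $\Theta_0(v')$ as faces of $\Theta_\flat(v')$.

A \emph{neighbour} is a vertex dual to a triangle that shares a side with $P$. Let $z$ be the character directed along this side. On the component of the neighbour, $z$ is a multiple of $t^h$ for a suitable coordinate $t$ and some $h\neq0$. Suppose that parallel edges join the points $y_i$ of the central component to the points $y_i'$ of the neighbour. The residue formula of Section \ref{sec:types} gives
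\begin{equation}\label{eq:match}
\big(t(y_i')/t(y_j')\big)^h=z(y_i)/z(y_j).
\end{equation}
So the moduli of the neighbours are algebraic over those of the central component, and the other vertices are trivalent. In type $\Theta_\flat(v')$, the central component lies on the hypersurface $z(y_1)=z(y_2)$ of $\mathcal M_{0,r+1}$, where $y_1,y_2$ belong to the merging edges. Hence $\Theta_\flat(v')$ is tight whenever it occurs.

\begin{Lemma}\label{lem:collapse}
If $(P,v)$ is movable, then $\Theta_1$ has a reduction of dimension $r-2$. If $v\in\itr(P)$, we can choose it to specialise to a triangulation in which $P$ is the star of $v$.
\end{Lemma}

\begin{proof}
Refine $\mathcal S$ to a regular triangulation with vertex set $B$. If $v$ is interior, we can make $P$ the star of $v$, and Lemma \ref{lem:face} concludes. If $v\in\partial P$, the same lemma gives a reduction of type $\Theta_0(v)$ whose central component is generic in $\mathcal M_{0,r+1}$. It suffices to specialise it to type $\Theta_\flat(v)$.

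Put the two points $y_1,y_2$ belonging to $v$ at $0$ and $\infty$, and call the other special points $a_j$. Let $h_j$ be the order at $a_j$ of the character $z$ directed along the segment of $v$. At least three of the $h_j$ are non-zero. By \eqref{eq:match}, a power of $s:=t(y_1')/t(y_2')$ equals $\prod a_j^{h_j}$. So $((a_j),s)$ is the generic point of a coset of a torus, on which $s$ is not constant. Specialise along a component of the divisor $s=1$. The $a_j$ become generic on a component $H$ of $\{\prod a_j^{h_j}=1\}$. They stay distinct, while $y_1'$ and $y_2'$ collide. We must check that no other pair collides on a neighbour.

For a pair on a side parallel to that of $v$, one of the two points is a free coordinate on $H$. So the right side of \eqref{eq:match} is not $1$.

Let $a,a'$ be two of the $a_j$, on a common side of another direction. Their exponents $h_a,h_{a'}$ have the same sign. Let $h'_j$ be the orders of the character directed along this side. A collision would give, on $H$, an identity
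\[(a/a')^{\ast}\prod_j\big((a-a_j)/(a'-a_j)\big)^{h'_j}=1.\]
Some $h_j'$ is non-zero, since the orders at $0$ and $\infty$ have the same sign. For any such $j$, the zeros of $a-a_j$ on $H$ must cancel against another factor. The vector $(h_j)$ is then a combination of the exponent vectors of the two binomials. As $h_a$ and $h_{a'}$ have the same sign, the second binomial is $a'-a_l$ with $l\neq j$. So $(h_j)$ is supported on $a,a',a_j,a_l$, with $h_j=-h_a$ and $h_l=-h_{a'}$. By symmetry $h_j=-h_{a'}$, so $h_j=h_l$. Comparing multiplicities gives $h_j'=h_l'$. Thus $a_j$ and $a_l$ belong to the same side.

We also found that $h_j'\neq0$ implies $h_j\neq0$, so no other side is parallel to that of $v$. Hence $P$ is a triangle whose two other sides have two segments each. This contradicts movability.
\end{proof}

Let $(E,y_1,\dots,y_r)$ be the central component of this reduction. Let $M^P\supset M$ be the dual of $\rho(M_P)$, and define
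\[\varepsilon:M^P/M\longrightarrow\Pic^0E,\qquad m\longmapsto\textstyle\sum_j\langle m,u_j\rangle y_j.\]
For given $(E,\varepsilon)$, the tuples $(y_j)$ form a coset of an abelian subvariety of $E^r$ of dimension $r-2$, which contains the translations. Since the reduction has dimension $r-2$, the invariant $j(E)$ is transcendental and $(y_j)$ is generic in this coset, up to translation.

Choose a \emph{cusp}, that is, a valuation of $\overline{k(j(E))}$ with $\val j(E)=-1$. Over a complete extension, $E$ is a Tate curve $\G_m/q^\Z$ with $\val q=1$. There is a unique $\kappa\in M/M_P$ with
\[\val\varepsilon(m)\equiv\langle m,\rho(\kappa)\rangle\pmod\Z\qquad(m\in M^P).\]
Let $t\in\R^r$ be such that $\rho^{-1}(\sum t_ju_j)$ is a lattice point of class $\kappa$. Since the $u_j$ generate $\rho(M_P)$, the coset has points with $\val y_j=t_j$. Take one with generic residues. It is a generic point of the coset, so it defines a specialisation of our reduction.

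If $t_i=t_j$ with $i\neq j$, then $y_i$ and $y_j$ do not collide. Indeed, $y_i/y_j$ is either a non-constant monomial on the coset or a non-zero torsion point of $E$ of valuation zero. In the second case it is a root of unity other than $1$.

\begin{Lemma}\label{lem:land}
Let $v'\in P\cap M$ satisfy $[v']=\pm\kappa\neq0$. If $v'\in\itr(P)$ or $P$ is clean, then $A\cup\{v'\}$ is admissible. If $v\in\itr(P)$, some cusp has $\kappa=\pm[v]$.
\end{Lemma}

\begin{proof}
Write $v'=\sum\ell_jw_j$ with $\ell_j\geqslant0$ and $\sum\ell_j=1$, and put $t_j:=\ell_1+\dots+\ell_j$. Summation by parts gives
\begin{equation}\label{eq:abel}
\textstyle\sum t_ju_j=\rho(w_1-v').
\end{equation}
After inverting the Tate uniformisation if needed, we may use these $t_j$. Then $E$ specialises to a cycle with edges of lengths $\ell_j$. The slopes of these edges are dual to the spokes $v'w_j$, because $\sum\ell_j(w_j-v')=0$. Read backwards, \eqref{eq:abel} and Lemma \ref{lem:collapse} give the last assertion.

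If $v'$ is interior, take all $\ell_j>0$. The central vertex becomes the dual of the star of $v'$. Parallel edges now lie on distinct lines, so by \eqref{eq:match} each neighbour becomes the dual of a fan of triangles. We get a triangulation with vertex set $A\cup\{v'\}$. As at the end of Section \ref{sec:tri}, this set is admissible.

If $v'$ lies on the segment $w_1w_2$, take $\ell_j=0$ for $j>2$. As $P$ is clean, the neighbours are trivalent, and we obtain $\Theta_\flat(v')$. By Lemma \ref{lem:face}, the type $\Theta_0(v')$ occurs with generic central component. Specialise this component according to a triangulation of $P$ with vertices $w_1,\dots,w_r,v'$, and conclude as before.
\end{proof}

\begin{Lemma}\label{lem:park}
If $\varepsilon=0$, then $W$ degenerates.
\end{Lemma}

\begin{proof}
Take all $t_j=0$. Then $E$ specialises to $\mathbb P^1$ with $0$ glued to $\infty$, and with special points $a_j$ generic in the torus
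\[H:=\big\{\textstyle\prod_ja_j^{\langle m,u_j\rangle}=1\text{ for all }m\in M^P\big\}.\]
We first check that the neighbours stay smooth. The polygon $P$ does not have width one with respect to $M_P$, since $\varepsilon=0$ would then force two of the $y_j$ to be equal. So, with respect to $M_P$, either $P$ is twice a unimodular triangle or it has an interior lattice point.

In the first case, $E$ doubly covers a line. The ratios in \eqref{eq:match} are then identically $1$, and the neighbours are constant.

In the second case, consider the map with orders $u_j$ from a general $r$-pointed rational curve to the toric surface of $(P,M_P)$. The $u_j$ span $\rho(M_P)\otimes k$. So ramification at an unmarked point $\infty$, which reads $\sum a_ju_j=0$, imposes two conditions and does not occur. The primitive character directed along a side is a separable function that does not depend on the marked points of this side. So the marked points are unramified and have distinct images. The map is thus a birational immersion onto a curve of positive arithmetic genus, and it identifies two unmarked points. This means that $H$ dominates $\mathcal M_{0,r}$. Hence no ratio in \eqref{eq:match} specialises to $1$.

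We have obtained the type in which the weight of the central vertex of $\Theta_1$ is replaced by a loop of slope zero. Its cone has dimension $d-(r-3)$. The loop imposes two independent monomial equations on the $a_j$, so the type is tight. Apply Lemma \ref{lem:face} to the face on which only the loop survives. We get a reduction $C_1$ of dimension $d-1$, made of a smooth curve $C'$ of genus $g-1$ with two points $s,s'$ glued, and $\phi(s)=\phi(s')$.

Since $g\geqslant2$, some primitive segment of $\partial\Delta$ is not in $P$. Its leg overlaps no other leg, so $\phi$ is birational on $C'$. Hence $C'$ determines $(s,s')$ up to finitely many choices, and $C'$ is the generic curve of a family $W'$. By specialisation, $V(W')\subset\overline{V(W)}$ and $M^W\subset M^{W'}$.

Let $m\in M^{W'}$, and let $f$ be a function on $C'$ with divisor $D_m$. A power of $f$ is a multiple of a character, so $f(s)/f(s')$ is a root of unity. On the central component, $f$ reduces to a function with orders $\langle m,u_j\rangle$. Thus $m\in M^P$, and the root of unity equals $\prod a_j^{\langle m,u_j\rangle}=1$. So the torsion class of $D_m$ on $C$ reduces to zero in $\Pic^0C_1$. This semi-abelian variety is ordinary, because $C'$ has a reduction with rational components only. In equal characteristic, reduction to an ordinary semi-abelian variety is injective on torsion points. Hence $m\in M^W$.
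\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:move}]
By Lemma \ref{lem:park}, some $\varepsilon(m)$ has prime order. If this order is $p$, then $\val\varepsilon(m)\neq0$ at every cusp, as there are no roots of unity of order $p$. Otherwise $\val\varepsilon(m)\neq0$ at some cusp, since the torsion points of this order are Galois conjugate. So some cusp has $\kappa\neq0$, and Lemma \ref{lem:land} applies.
\end{proof}

\section{Combinatorics}\label{sec:comb}

We now turn the moves of Theorem \ref{thm:move} into a degeneration.

\begin{Theorem}\label{thm:degen}
Assume that $\Delta$ has a smooth vertex or a side of lattice length at least $6$. Then every family of genus $g\geqslant2$ degenerates.
\end{Theorem}

Throughout this section, we suppose that $W$ does not degenerate. Choose coordinates in which $\Delta$ lies above a side $I$ contained in the horizontal axis. In the first case, we arrange that the smooth vertex is $(0,0)$, with neighbours $(1,0)$ and $(0,1)$. In the second case, $I$ is the long side. Let $h$ be the least positive height of a point in any admissible set.

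In the first case $h=1$, and a \emph{frame} is the set $\{(0,0),(1,0),(0,1)\}$. In the second case, a frame consists of four consecutive lattice points of $I$ and one point of height $h$. A \emph{configuration} is a triple $(B,F,P')$, where $B$ is admissible, $F\subset B$ is a frame, and $P'$ is a convex polygon with vertices in $B$ such that $F\subset\partial P'$ and $B\cap\itr(P')\neq\varnothing$.

\begin{Proposition}\label{prop:exists}
There is a configuration.
\end{Proposition}

\begin{Proposition}\label{prop:none}
A configuration cannot minimise the area of $P'$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:degen}]
There are finitely many configurations, so the two propositions contradict each other.
\end{proof}

Both propositions rest on the following consequence of Theorem \ref{thm:move}.

\begin{Lemma}\label{lem:height}
Let $(P,v)$ be movable, and suppose that $P$ contains two consecutive lattice points of $I$, so that $M_P=\Z\times h_P\Z$. If $\itr(P)$ has a lattice point at every integer height in $[1,h_P/2]$, then $h_P\geqslant2h$. In particular, $A\cap P$ contains no frame.
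\end{Lemma}

\begin{proof}
Since $\kappa\neq0$, one of the classes $\pm\kappa$ is given by a height in $[1,h_P/2]$. So an admissible set has a point at this height. If $A\cap P$ contained a frame, then $h_P$ would divide $h$. The hypothesis would hold, because a triangle with base of length at least $3$ has interior lattice points at all heights up to half its own.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exists}]
If a point of $\partial$ has height $h$, take $P'=\Delta$. We may thus assume that we are in the second case and that no such point exists. Write $I=[w^-,w^+]$. Let $y^\pm\in\partial\setminus I$ be the neighbours of $w^\pm$ on $\partial\Delta$. Cut $I$ at a lattice point $o$ into parts $I^-$ and $I^+$ of length at least $3$.

Take an admissible set $B$ with points of height $h$, and let $s$ be the first or last of them. Put $A:=B\setminus\{s\}$ and $\Pi:=\conv(A\setminus I)$, so that $s\notin\Pi$. As $g\geqslant2$, there is a point $v\in A\cap\itr(\Delta)$. After a reflection, $v$ lies on or to the right of the segment $oy^-$. Let $d_1,\dots,d_m$ be the points of $A\cap\partial\Pi$ visible from $o$, from left to right.

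\emph{Case 1: $s$ is strictly to the left of the ray $od_1$.} Remove from $B$ the points of $I$ to the left of $o$, and take the convex hull. It has $s$ and $I^+$ on its boundary. It contains the triangle $osy^-$ and the part of $\Delta$ to the right of $oy^-$, so $v$ is in its interior.

\emph{Case 2: $s$ is on or to the right of the line $w^+d_m$.} Then $s$ is strictly to the right of the ray $od_m$, and so it is interior to the triangle $ow^+y^+$. The point $d_m$ lies in this triangle, strictly to the left of the line $os$ and weakly to the left of the line $w^+s$. So it is interior to the convex quadrilateral $w^-osy^+$, which has $I^-$ and $s$ on its boundary.

\emph{Case 3: otherwise.} Along the chain $d_1,\dots,d_m$, the heights decrease, then stay constant, then increase. Consider, in this order, the following polygons:
\begin{itemize}
\item $\conv(I^-,d_j,d_{j+1})$ for each decreasing step;
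\item the convex hull of $I$ and the lowest of the $d_j$;
\item $\conv(I^+,d_j,d_{j+1})$ for each increasing step.
\end{itemize}
A supporting line of $\Pi$ separates each of them from $\Pi$, so none has a point of $A$ in its interior. Two consecutive ones share a triangle $\conv(I^\pm,d_j)$. The first contains $\conv(I^-,d_1)$ and the last contains $\conv(I^+,d_m)$. As $s\notin\Pi$ and no point of $\Pi$ is lower than $s$, the point $s$ is interior to one of these polygons, say $P$.

By Lemma \ref{lem:height}, $h_P\geqslant2h$. So $[s]\neq0$, and Theorem \ref{thm:move} lets us replace $s$ by any interior lattice point of $P$ of height $h$. Each triangle $\conv(I^\pm,d_j)$ in $P$ has height at least $2h$, so it has such a point in its interior. We can therefore pass $s$ from one polygon to the next, and finally into the interior of $\conv(I^-,d_1)$. This is Case 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:none}]
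Suppose that $P'$ has minimal area. Since $\conv(F)$ has no interior point in $B$, there is a vertex $c\notin F$ of $P'$. Put $R:=\conv(B\cap P'\setminus\{c\})$. Among all minimal configurations and all such $c$, choose one for which $R$ has minimal area.

By minimality of $P'$, the polygon $R$ has no interior point in $B$. So the points $c_1,\dots,c_l$ of $B\cap\itr(P')$ lie along the chain of $\partial R$ that faces $c$. The ends $c_0,c_{l+1}$ of the chain are the neighbours of $c$ in $B\cap\partial P'$. Lemma \ref{lem:height}, applied to $P'$, shows that $l\geqslant2$.

Let $a\in F$ be the origin in the first case, and the second of the four points on $I$ in the second case. Both neighbours of $a$ on $\partial P'$ belong to $F$. So $a$ is not on the chain, and $\partial R$ agrees with $\partial\Delta$ near $a$. The segment $ac$ meets the chain at a point $\xi$. Call $i\in\{1,\dots,l\}$ a \emph{crossing index} if $\xi$ lies between $c_{i-1}$ and $c_{i+1}$ on the chain, an end being allowed only if it is $c_0$ or $c_{l+1}$. There is one crossing index, or two consecutive ones.

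For a crossing index $i$, put $Q:=\conv(a,c_{i-1},c,c_{i+1})$. The points $a$ and $c$ lie strictly on opposite sides of the line $c_{i-1}c_{i+1}$. Otherwise $a$ would lie between $c_{i-1}$ and $c_{i+1}$, which would put both on $\partial P'$ and give $l=1$. The only point of $B$ interior to $Q$ is $c_i$. A side of $Q$ can contain further points of $B$ only if it runs along $\partial R$ from $a$, hence along $\partial\Delta$. So $Q$ is clean.

Every non-zero class of $M/M_Q$ is represented, up to sign, in the closed triangle $ac_{i-1}c_{i+1}$, since this triangle is half of a parallelogram spanned by vectors of $M_Q$. Move $c_i$ into it by Theorem \ref{thm:move}. This keeps $F$, $P'$ and $c$. If $c_i$ were a vertex of $R$, it would shrink $R$. So $c_i$ lies in the interior of a side of $R$, and this side is the same for both crossing indices if there are two.

By Lemma \ref{lem:height}, the pair $(R,c_i)$ is not movable. Now $R$ has a side of length at least $3$ on $\partial\Delta$ in the second case. The same holds in the first case if $R$ is a triangle, because its hypotenuse then contains $c_1,\dots,c_l$. So exactly two segments of $R$ are not parallel to the side containing $c_i$. All points of $B\cap R$ then lie on two parallel lines, one through $a$ and one through $c_i$. As $F\subset R$, these are the horizontal lines of heights $0$ and $h$, after exchanging the axes if necessary in the first case.

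Number the chain from left to right, and let $i$ be the largest crossing index. We compare points of height $h$ by their abscissae. Then $\xi\leqslant c_i$ or $i=l$. Put $a^+:=a+(1,0)\in F$. The segment $a^+c$ reaches height $h$ at a point $\xi^+$ with $\xi<\xi^+<\xi+1$. In both cases $\xi^+\leqslant c_{i+1}$; for $i=l$, this is because $cc_{l+1}$ lies on $\partial P'$. Hence
\[P:=\conv(a,a^+,c_{i+1},c,c_{i-1})\]
is the union of a trapezoid of height $h$ and the triangle $c_{i-1}c_{i+1}c$. Its only interior point in $B$ is $c_i$, and $h_P$ divides $h$. The bases of the trapezoid have lengths $1$ and at least $2$, so it has interior lattice points at all intermediate heights. This contradicts Lemma \ref{lem:height}.
\end{proof}

\section{Monodromy in genus zero and one}\label{sec:mono}

Put $\gamma:=0$ if $n=[M:M_\Delta]$ equals $1$, and $\gamma:=1$ otherwise. Let $\cW$ be the variety of triples $(C,(x_i),\phi)$ over the locus $W_\gamma$ of Section \ref{sec:obs}. It is irreducible by Lemma \ref{lem:low}.

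\begin{Theorem}\label{thm:mono}
Let $\Delta$ be long, or smooth with $b\geqslant9$ and $p_a\geqslant2$. Then $\cW$ is non-empty, its general member is birational onto a nodal curve, and the monodromy on the nodes is the full symmetric group.
\end{Theorem}

We will show that the monodromy group is doubly transitive and contains a transposition. Let $R_\phi$ be the zero divisor of $d\phi$ away from the marked points.

\begin{Lemma}\label{lem:jets}
Let $Z$ be an effective divisor on $C$, of multiplicity at most one at the $x_i$, with $\deg Z+\deg R_\phi<b$. Then $\cW$ is smooth at $\phi$, and the jets of $\phi$ along $Z$ vary submersively when $\phi$ and the embedding of $Z$ vary. At a marked point, the jet is the point $\phi(x_i)$ of the boundary divisor.
\end{Lemma}

\begin{proof}
The normal sheaf $\mathcal N$ is the cokernel of $T_C(-\sum x_i)\to N\otimes\mathcal O_C$. Modulo torsion, it is $\omega_C(\sum x_i-R_\phi)$. So the obstruction spaces $H^1(\mathcal N)$ and $H^1(\mathcal N(-Z))$ vanish.
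\end{proof}

In this range, conditions on jets therefore have their expected codimension. To produce singular curves, we count points over finite fields.

Let $C'$ be an integral projective curve with generalised Jacobian $J$. Let $u_1,\dots,u_r$ be primitive vectors of a lattice $\Lambda$, and define $S:J^r\to\Lambda\otimes J$ by $S(\xi)=\sum u_i\otimes\xi_i$. For $I\subset\{1,\dots,r\}$, put $\delta_I:=\dim S(J^I)$, and let $\delta:=\dim S(J^r)$.

\begin{Lemma}\label{lem:count}
Assume that $r-|I|>2(\delta-\delta_I)$ for every proper subset $I$. Fix a connected component of a non-empty fibre of $S$. The $r$-tuples of distinct smooth points of $C'$ whose Abel images lie in it form an irreducible variety of dimension $r-\delta$.

If $C'$ maps birationally to a curve $C''$ with a larger value of $\delta$, then the corresponding sets for $C''$ have dimension less than $r-\delta$.
\end{Lemma}

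\begin{proof}
By spreading out, we may assume that the data are defined over $\mathbb F_q$, and we let $q$ grow. Let $\mathcal G$ be the quotient of $J^r$ by the reduced identity component of $\ker S$. Our set is a fibre of a map to $\mathcal G$, so its components have dimension at least $r-\delta$.

Count its points by summing over the characters $\chi$ of $\mathcal G(\mathbb F_q)$, allowing the points to coincide for now. Each $\chi$ contributes $|\mathcal G(\mathbb F_q)|^{-1}$ times a root of unity times a product of $r$ character sums over $C'$. By class field theory and Weil's bound \cite{Se,We}, the $i$-th sum is $O(q^{1/2})$ unless $\chi$ is trivial on the $i$-th copy of $J(\mathbb F_q)$. There are $O(q^{\delta-\delta_I})$ characters that are trivial exactly on the copies in $I$. Together they contribute
\[O\big(q^{(r+|I|)/2-\delta_I}\big),\]
which is $o(q^{r-\delta})$ for proper $I$. The map $J^r(\mathbb F_q)\to\mathcal G(\mathbb F_q)$ is onto, as its kernel is connected. So only the trivial character is trivial on all copies, and the count is $(1+o(1))q^{r-\delta}$.

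On a diagonal, two of the sums are replaced by one sum of size $O(q)$. This keeps the error bounds and removes a factor $q$ from the main term. So the diagonals are negligible, and the Lang--Weil estimate gives the first assertion. For $C''$, no $\delta_I$ is smaller, so every term is $o(q^{r-\delta})$.
\end{proof}

We apply this to the $\nu_i$ and to curves $C'$ with normalisation $C$ and arithmetic genus $G\leqslant\gamma+2$. A tuple lies over $\ker S$ exactly when $\phi$ exists and factors through $C'$. Let $G_u$ be the dimension of the unipotent part of $J$, and consider the span of the $\nu_i$ with $i\in I$.
\begin{itemize}
\item If $I$ is empty, then $\delta-\delta_I\leqslant2G$, and we need $b>4G$.
\item If the span is a line in $N_\Q$, then $\delta-\delta_I\leqslant G$. We need more than $2G$ of the $\nu_i$ outside every such line.
\item If the span is $N_\Q$, then $\delta_I=\delta$, unless the span in $N\otimes k$ is a line. In that case $\delta-\delta_I\leqslant G_u$, and it suffices to have more than $2G_u$ of the $\nu_i$ outside this line. If $p\mid n$ and $G_u\leqslant1$, then again $\delta_I=\delta$.
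\end{itemize}

For long $\Delta$ we have $b\geqslant18$, with at least $12$ vectors outside every line of $N_\Q$. If $p\nmid n$, there are at least $6$ outside every line of $N\otimes k$.

Let $\Delta$ be smooth as in Theorem \ref{thm:mono}, so that $G\leqslant2$. Adjacent sides are independent over $k$. If at most two $\nu_i$ lay outside a line of $N\otimes k$, then $\Delta$ would be a unit triangle or a quadrilateral with two opposite unit sides, and $p_a$ would be $0$. So there are at least three.

Suppose that at most four $\nu_i$ lie outside a line of $N_\Q$. Then $\Delta$ has a horizontal side, say, and at most four non-horizontal primitive segments. The two next to this side have height one. Since $p_a>0$, there are two more, of equal height, and smoothness at the opposite end forces this height to be one. We call such a polygon \emph{narrow}. The horizontal character $z$ then has two simple zeros and two simple poles. For narrow $\Delta$, we fix these four points, use only curves $C'$ to which $z$ descends, and apply Lemma \ref{lem:count} with $\Lambda=\Z$ to the remaining $b-4>2G$ points.

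\begin{proof}[Proof of Theorem \ref{thm:mono}]
Lemma \ref{lem:count} with $C'=C$ shows that $\cW$ is non-empty. For fixed $(C,\eta)$, the tuples $(x_i)$ depend on $b-2\gamma$ parameters.

\emph{Ramification.} We claim that $\deg R_\phi\leqslant2$ outside a set of codimension two. If $p\mid n$, the first coordinate $z$ of $\phi$ has divisor divisible by $p$ and is not a $p$-th power. So $dz/z$ is a non-zero regular form on a curve of genus one, and $R_\phi=0$.

Let $p\nmid n$. If some line of $N\otimes k$ misses at most four of the $\nu_i$, then $\gamma=0$ and a component of $d\log\phi$ has at most four poles, all simple. It has at most two zeros, and the claim follows. Otherwise, note that a map with $\deg R_\phi\geqslant3$ factors through a curve of arithmetic genus $\gamma+2$. This curve has two cusps, or one point with ring $k[[t^3,t^4,t^5]]$ if $p\neq2$, or one point with ring $k[[t^2,t^5]]$ if $p=2$. Such curves depend on at most two parameters, and each imposes four conditions by Lemma \ref{lem:count}. This proves the claim.

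By Lemma \ref{lem:jets}, the general $\phi$ is an immersion with distinct boundary points, no tangent branches and no triple point. So it is birational onto a nodal curve.

\emph{Double transitivity.} Let $C'$ be obtained by gluing $s$ to $t$ and $s'$ to $t'$. For $\gamma=0$, the group $\ker S$ is connected. For $\gamma=1$, its components over $\eta$ correspond to the lifts of $\eta$ to an $n$-torsion point of $J$. Let $f$ be a function with divisor $n((\eta)-(0))$. The lifts are the solutions of
\[\zeta^n=f(s)/f(t),\qquad\zeta'^n=f(s')/f(t').\]
These equations define an irreducible variety as the four points vary, since $f$ is not an $l$-th power for any prime $l$ dividing $n$. For narrow $\Delta$, the points $t,t'$ are the images of $s,s'$ under the involution defined by $z$.

In all cases, Lemma \ref{lem:count} shows that the space of maps with two ordered double points has a single component of dimension $\dim\cW$, and none larger. So the monodromy is doubly transitive.

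\emph{A divisor of tangencies.} Let $C'$ be the tacnodal curve whose functions $F$ satisfy $F(s)=F(t)$ and $dF(s)=\lambda\,dF(t)$. If $p\nmid n$ and $\Delta$ is not narrow, any $\lambda\neq0$ is allowed, and $\delta=2\gamma+4$. By the last assertion of Lemma \ref{lem:count}, the general map through $C'$ has $d\phi(s)\neq0$, so it determines $\lambda$.

If $p\mid n$, choose the value of $\lambda$ for which the invariant differential of $C$ agrees at $s$ and $t$. Then $\eta$ lifts to an $n$-torsion point of $J$, and $\delta=2\gamma+3$. If $\Delta$ is narrow, $t$ and $\lambda$ are determined by $s$ and $z$.

In each case we obtain a variety of dimension $\dim\cW-1$ of triples $(\phi,s,t)$, where $s$ and $t$ are tangent immersed branches.

Its image in $\cW$ is a divisor. Indeed, its fibres have dimension at most one and are finite over birational maps. A non-birational map factors through a cover of degree $j\geqslant2$, for which the marked points form $b/j\geqslant3$ unramified fibres. Such tuples depend on at most $2j-2+b/j$ parameters. Under our hypotheses, this is at most $b-2\gamma-3$; the only exception would be $(b,j)=(9,3)$, where $p_a=1$.

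\emph{A transposition.} At a general point of this divisor, $\deg R_\phi\leqslant2$. Lemma \ref{lem:jets} with $\deg Z=6$ shows that $\phi$ is an immersion there. With $\deg Z\leqslant8$, it then shows that the contact at $(s,t)$ has order exactly two, that no other pair of branches is tangent, and that the boundary points are distinct.

Near this point, the scheme of unordered pairs of distinct points with the same image is finite over $\cW$. It is \'etale except at $\{s,t\}$, where it has degree two and, by Lemma \ref{lem:jets}, is smooth over $k$. So the local monodromy exchanges two nodes and fixes the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
Consider first the primitive families of genus $g\geqslant1$, for any $\Delta$ as in Theorem \ref{thm:mono}. Let $U$ be the component of $V_\gamma$ given by $\cW$. By Theorem \ref{thm:degen} and Lemma \ref{lem:low}, every primitive component of $V_g$ contains the primitive component of $V_1$ in its closure. If $\gamma=1$, the latter is $U$. If $\gamma=0$, it is all of $V_1$, and its closure contains $U$ by Lemma \ref{lem:branches}.

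Conversely, a component whose closure contains $U$ is primitive, since a limit of principal divisors is principal. By Theorem \ref{thm:mono} and Lemma \ref{lem:branches}, there is exactly one primitive component for each $1\leqslant g\leqslant p_a$.

Now let $\Delta$ be long and $M_\Delta\subset M'\subset M$. The polygon is also long with respect to $M'$. By Section \ref{sec:obs}, there is at most one component with lattice $M'$, and there is none if $g>|\itr(\Delta)\cap M'|$. For the remaining values of $g$, push the primitive component for $M'$ forward to $X$. By Lemma \ref{lem:jets}, the boundary points of its general member have distinct images in $X$, since this already holds for the curves of $U$ in its closure. So the map stays birational, and we obtain a component with lattice $M'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Here $M_\Delta=M$, so all families are primitive. We may assume $p_a\geqslant1$. If $\Delta$ has $e\leqslant b$ sides, the Hodge index theorem gives
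\[b^2\geqslant K_X^2\cdot\Li^2=(12-e)(2p_a-2+b).\]
In particular $b\geqslant6$. As in the proof of Lemma \ref{lem:park}, the general rational curve is immersed. It is nodal by Lemma \ref{lem:jets}. By Lemma \ref{lem:branches} and Theorem \ref{thm:degen}, every $V_g$ is non-empty and has nodal general members.

The varieties $V_0$ and $V_1$ are irreducible by Section \ref{sec:obs}, and $V_{p_a}$ is open in $|\Li|$. The variety $V_{p_a-1}$ is irreducible too, since its components are hypersurfaces in the closure of the irreducible set of curves singular at a point of $T$. This settles $p_a\leqslant3$. The previous proof settles $p_a\geqslant4$ with $b\geqslant9$. By the inequality above, only the case $b=e=8$ and $p_a\geqslant4$ remains.

In this case the toric divisors have $\Li\cdot D_i=1$ and $D_i^2=-a_i$, with $\sum a_i=12$. Each $a_i$ is at least $1$, since otherwise $\Delta$ would have width one. So at least four of the $a_i$ equal $1$. The corresponding divisors are orthogonal to $\Li+K_X$, whose square $2p_a-6$ is positive, so they are disjoint. The $a_i$ therefore alternate between $1$ and $2$. Thus $\Delta$ is the square $[0,3]^2$ with its four corners cut off, $p_a=4$, and only $V_2$ is in question.

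Take two distinct points of $T$, say with first coordinates $z_1\neq z_2$. The sections $(z-z_1)^2\cdot\{w,zw,w^2\}$ are singular at the first point and generate the $1$-jets at the second. So two singular points always impose six conditions. The curves with two singular points in $T$ thus form an irreducible set of dimension at most $11-6+4=9=\dim V_2$. Hence $V_2$ is irreducible.
\end{proof}

\section{Pairs $(X,\Li)$ with unexpected components}\label{sec:unexpected}

Over $\mathbb C$, it is expected in \cite{LT} that every component of positive genus degenerates to smaller genus. In characteristic $p$ this fails for arbitrarily ample $\Li$.

\begin{Proposition}
Let $\Delta$ be long. Assume that $n=[M:M_\Delta]$ is divisible by $p$ and is not a power of $p$. Then the closure of the primitive component of $V_1$ does not contain $V_0$.
\end{Proposition}

\begin{proof}
Otherwise, the generic curve $C$ of $W_1$ has a stable reduction in which one rational component carries all the marked points. If the elliptic curve $C$ has good reduction, then $\eta=\sum\alpha_ix_i$ reduces to zero, so its order is a power of $p$. If $C$ is a Tate curve, then $\eta$ has valuation zero. It is then a root of unity, and its order is prime to $p$. Neither is possible, as $\eta$ has order $n$.
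\end{proof}

For an example, take $p=3$ or $p=5$, and let $\Delta$ be any multiple, by a factor at least $6$, of the triangle with vertices $(0,0)$, $(1,0)$ and $(2,15)$. Here $n=15$. By Theorem \ref{thm:long}, the variety $V_1$ has four components, exactly as over $\mathbb C$, although the primitive one does not contain $V_0$ in its closure.

\begin{thebibliography}{CHT25}
\bibitem[CHT22]{CHT22} K. Christ, X. He, I. Tyomkin, \emph{Degeneration of curves on some polarized toric surfaces}, arXiv:2012.06766.
\bibitem[CHT23]{CHT23} K. Christ, X. He, I. Tyomkin, \emph{On the Severi problem in arbitrary characteristic}, Publ. Math. IH\'ES 137 (2023); arXiv:2005.04134.
\bibitem[CHT24]{CHT24} K. Christ, X. He, I. Tyomkin, \emph{Balancing properties of tropical moduli maps}, arXiv:2403.15686.
\bibitem[CHT25]{CHT25} K. Christ, X. He, I. Tyomkin, \emph{The irreducibility of Hurwitz spaces and Severi varieties on toric surfaces}, arXiv:2501.16238.
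\bibitem[EGA]{EGA} A. Grothendieck, J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$}, Publ. Math. IH\'ES 28 (1966).
\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem[GM]{GM} A. Gathmann, H. Markwig, \emph{The numbers of tropical plane curves through points in general position}, J. reine angew. Math. 602 (2007).
\bibitem[Ha]{Ha} J. Harris, \emph{On the Severi problem}, Invent. Math. 84 (1986).
\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.
\bibitem[La]{La} L. Lang, \emph{Monodromy of rational curves on toric surfaces}, arXiv:1902.08099.
\bibitem[LT]{LT} L. Lang, I. Tyomkin, \emph{A note on the Severi problem for toric surfaces}, arXiv:2007.11550.
\bibitem[Mi]{Mi} G. Mikhalkin, \emph{Enumerative tropical algebraic geometry in $\R^2$}, J. Amer. Math. Soc. 18 (2005).
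\bibitem[Se]{Se} J.-P. Serre, \emph{Algebraic groups and class fields}, Springer, 1988.
\bibitem[Ty07]{Ty07} I. Tyomkin, \emph{On Severi varieties on Hirzebruch surfaces}, arXiv:math/0607807.
\bibitem[Ty13]{Ty13} I. Tyomkin, \emph{On Zariski's theorem in positive characteristic}, arXiv:1103.3180.
\bibitem[Ty14]{Ty14} I. Tyomkin, \emph{An example of a reducible Severi variety}, arXiv:1311.6124.
\bibitem[We]{We} A. Weil, \emph{Basic number theory}, third edition, Springer, 1974, Appendix V.
\end{thebibliography}

\end{document}
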